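\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}^2}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\tO}{\tilde O}
\newcommand{\la}{\lessapprox}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

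\title{Quasicrystalline Ground States for the Ohta-Nakazawa Model\\ in a Ternary System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground states of the three-dimensional sharp-interface Ohta-Nakazawa energy for a family of parameters with equal surface tensions and positive definite interaction matrices. For every badly approximable number $\alpha\in(0,1)$ we find parameters for which no periodic partition is a ground state, and every minimizing sequence converges locally to flat lamellae stacked in the Sturmian order of slope $\alpha$. At a symmetric composition the same proof shows that the periodic lamellar phase $ABCB$ is the unique ground state.
\end{abstract}

\section{Introduction}

The Ohta-Nakazawa (ON) model \cite{NO} describes microphase separation in melts of triblock copolymers. In the strong segregation limit, the three monomer species occupy sets $\Omega_1,\Omega_2,\Omega_3$ of finite perimeter which partition a torus $\T=\RR^3/\Gamma$. With $\chi_i=\one_{\Omega_i}$, the free energy is
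\begin{equation}\label{J}
J(\chi)=\sum_{i<j}\HH(\partial^*\Omega_i\cap\partial^*\Omega_j)
+\sum_{i,j=1}^2\frac{\gamma_{ij}}2\int_\T(\chi_i-\omega_i)(-\Delta)^{-1}(\chi_j-\omega_j).
\end{equation}
The matrix $[\gamma_{ij}]$ is symmetric and positive definite, and a partition is admissible if $|\Omega_i|=\omega_i|\T|$ for $i=1,2$. This is the sharp-interface form of the energy considered by Joo, Xu and Zhao \cite{JXZ}, who proved that its volume-constrained Allen-Cahn flow is globally well posed. That flow is a tool for finding equilibria. The underlying question is which patterns minimize the energy in a large sample, and whether they are periodic.

For ternary systems little is known about this question. In one dimension Ren and Wei \cite{RW} constructed cyclic local minimizers $ABC\,ABC\cdots$ and conjectured that global minimizers are cyclic. Xu and Du \cite{XD} disproved this by comparing periodic candidates. They record the belief that, under suitable conditions, optimal patterns are periodic in the limit of many layers, and note that a proof is missing. Global minimizers have been described for a degenerate matrix in one dimension \cite{vGP} and in a two-dimensional limit where two species have vanishing volume \cite{ABLW}. For binary systems, Alberti, Choksi and Otto \cite{ACO} proved uniform distribution of the energy, and Daneri and Runa \cite{DR} obtained exact lamellae for isotropic kernels of fast decay. Recently Reggiani \cite{Re} proved that periodic lamellae minimize the sharp-interface Ohta-Kawasaki energy at equal volume fractions in dimensions $2\le d\le7$. That is the result closest to ours.

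We solve the ternary problem in three dimensions for parameters of the form
\begin{equation}\label{par}
\omega_1=\frac\theta2,\quad \omega_2=\frac{1-\theta}2,\qquad
\gamma_{ij}=\gamma\,(4+\delta w_iw_j),\qquad w_1=\frac{1-\theta}2,\quad w_2=-\frac\theta2,
\end{equation}
where $\gamma>0$ is arbitrary and $\delta>0$ is small. These matrices are positive definite. Our main result, Theorem \ref{main}, shows that periodicity can fail.

\begin{quote}
\emph{Let $\alpha\in(0,1)$ be badly approximable. For every small $\delta$ there is $\theta$ close to $\alpha$ such that the infimum of $J(\chi)/|\T|$ over all lattices $\Gamma$ and all admissible partitions is not attained. Near most points, every minimizing sequence converges to a stack of flat layers. Every second layer consists of species $3$, and the other layers consist of species $1$ and $2$ in the order of a Sturmian word of slope $\alpha$.}
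\end{quote}

\noindent For $\alpha=(\sqrt5-1)/2$ the ground state is a Fibonacci quasicrystal. For $\theta=1/2$ we show that the infimum is attained, and only by the periodic stack $1323\,1323\cdots$. This is the lamellar phase $ABCB$ proposed in \cite{NO}. No assumption is made on the shape or topology of competitors.

Sturmian ground states are classical for one-dimensional lattice gases and Frenkel-Kontorova chains \cite{Hu,BB,Au,EKM}, and the mechanism that orders our layers is the one found there. In those models the chain is given in advance. Here an isotropic continuum energy has to produce it. We know of no earlier proof of aperiodic order for such an energy of perimeter and Coulomb type; see \cite{BL} for the general crystallization problem.

The proof has three parts. First we give a new proof of the binary inequality of \cite{Re}, with a pointwise remainder that controls all defects of a lamellar pattern. The vector fields used for this are in the spirit of the entropies of Jin and Kohn \cite{JK}. Next we calibrate the one-dimensional problem, closing the gaps of an invariant Cantor set by stable and unstable curves as in \cite{MMP}. Finally we transplant this calibration to regions without defects and let the defects pay for the gluing, a strategy used for periodic stripes in \cite{GS}.

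Two difficulties arise. Infinitely many stackings have nearly the optimal energy, so there is no energy gap. Moreover, a layer with an asymmetric environment gains energy at first order by bending. We handle bending with a second calibrating function, which turns this first-order term into a divergence and a quadratic remainder.

Throughout the paper $L=\log(1/\delta)$. Constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $\alpha$. We write $A\la B$ if $A\le CL^CB$, and $A=\tO(B)$ if $|A|\la B$. The parameter $\delta$ is always small in terms of $\alpha$. A number $\alpha$ is badly approximable if $\operatorname{dist}(n\alpha,\ZZ)\ge c/n$ for all $n\ge1$. In that case, for every $f$ of bounded variation on $\RR/\ZZ$ and every $t$,
\begin{equation}\label{koksma}
\Big|\sum_{j=1}^nf(t-j\alpha)-n\int_0^1f\Big|\lesssim \operatorname{Var}(f)\log(n+1);
\end{equation}
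see \cite[Chapter 2, Theorems 3.4 and 5.1]{KN}. For slicing and other standard facts on sets of finite perimeter we refer to \cite{AFP}.

\section{Ground States of the Sharp-Interface ON System}

We assume \eqref{par}, with $|\theta-\alpha|\le\delta L^2$. A dilation changes $\gamma$ and multiplies $J$ by a constant. We may therefore take $\gamma=2/\sigma$, where $\sigma=4/3+\tO(\delta)$ will be chosen in Proposition \ref{calib}. Put
\[
u=2(\chi_1+\chi_2)-1,\qquad w=w_1\chi_1+w_2\chi_2,\qquad E=\nabla\Delta^{-1}u,\qquad F=\nabla\Delta^{-1}w .
\]
Admissibility means that $u$ and $w$ have mean zero. The fields $E,F$ belong to $W^{1,p}$ for all $p<\infty$. Let $\Sigma=\partial^*\{u=1\}$, with outer normal $\nu$, and let $\Sigma_{12}=\partial^*\Omega_1\cap\partial^*\Omega_2$. Then
\begin{equation}\label{energy}
\cE(\chi):=\sigma J(\chi)=\sigma\HH(\Sigma)+\sigma\HH(\Sigma_{12})+\int_\T\big(|E|^2+\delta|F|^2\big).
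\end{equation}

\subsection{A Lower Bound with a Defect Measure}

Write $D=\nabla E$ and $\hat E=E/|E|$, with any unit vector where $E=0$. Let
\[
V(r)=\sigma-2r+\tfrac23r^3\quad(0\le r\le\tfrac43),\qquad V(r)=V(\tfrac43)\quad(r\ge\tfrac43),
\]
and set $\beta(r)=\min\{1,(|r-1|-\delta^{9/10})_+^2\}$ and $\tilde V=V-\beta/10$. For $r,x\le4/3$ we have $V(r)-V(x)-V'(x)(r-x)=\frac23(r-x)^2(r+2x)$. It follows that $\tilde V\ge\sigma-4/3$ everywhere, and that
\begin{equation}\label{tangent}
\tilde V(r)\ge V(x)+V'(x)(r-x)+(r-x)^2\qquad\text{if } r\le\tfrac43,\ |x-1|\le\delta^{9/10}.
\end{equation}
The \emph{defect measure} of $\chi$ is
\begin{align*}
\fn={}&|E|^2\Big(|D-u\hat E\otimes\hat E|^2\,\one_{|E|<4/3}+\one_{|E|\ge4/3}\Big)\ud X\\
&+\big(|\nu-\hat E|^2+\beta(|E|)\big)\HH\llcorner\Sigma+\HH\llcorner\Sigma_{12}.
\end{align*}

\begin{lemma}\label{binary}
Every admissible partition satisfies
\begin{equation}\label{lower}
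\cE(\chi)-|\T|\ge c\,\fn(\T)+\int_\Sigma\tilde V(|E|)\ud\HH+\delta\int_\T|F|^2 .
\end{equation}
Moreover, $\HH(\Sigma\cap B_1(X))\lesssim1+\fn(B_3(X))$ for its periodic extension and all $X\in\RR^3$.
\end{lemma}

\begin{proof}
Let $r=|E|$ and $f=(\sigma-V)/2$. Thus $f=r-r^3/3$ for $r\le4/3$, and $f=44/81$ beyond. Let $g=r^2/6$ for $r\le4/3$, and $g=(44r-16)/(81r^2)$ beyond. Then $g$ is continuous,
\[
2g+rg'=f/r-f',\qquad g\ge0,\qquad g+rg'\ge0 .
\]
At $r=4/3$ we use right derivatives; the choice is immaterial because $\nabla r=0$ a.e.\ on that set. The symmetric matrix $uD$ has trace one, so we can write
\[
uD=(1-a)\hat E\otimes\hat E+\hat E\otimes v+v\otimes\hat E+A,\qquad v\perp\hat E,\quad A\hat E=0,\quad\operatorname{tr}A=a .
\]
For $\xi=f(r)\hat E$ and $Y=g(r)E$, the identity $\nabla r=D\hat E$ gives
\begin{align*}
u\Div\xi&=f'+(f/r-f')a,\\
\Div Y\Div E-\operatorname{tr}(\nabla Y\nabla E)&=(2g+rg')(a-|v|^2)-(g+rg')a^2-g|A|^2 .
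\end{align*}
The second expression has integral zero over $\T$. Subtracting it from the first, we obtain
\[
2\int_\Sigma\xi\cdot\nu=\int_\T u\Div\xi\ge\int_{\{r<4/3\}}\Big(1-r^2+\frac{r^2}6|D-u\hat E\otimes\hat E|^2\Big).
\]
On $\Sigma$ we have $\sigma-2\xi\cdot\nu=\tilde V(r)+\beta(r)/10+f(r)|\nu-\hat E|^2$. The last two terms dominate $c(|\nu-\hat E|^2+\beta)$. Inserting this in \eqref{energy} proves \eqref{lower}.

Finally, $1\lesssim\xi\cdot\nu+C(|\nu-\hat E|^2+\beta)$ on $\Sigma$. Multiply by a cutoff and apply the divergence theorem in $\{u=1\}$. The interior estimate $\|D\|_{L^2(B_2)}^2\lesssim1+\|E\|^2_{L^2(B_3)}\lesssim1+\fn(B_3)$ then gives the last assertion.
\end{proof}

Fix an auxiliary number $\eta>0$, which will tend to zero at the end, and define
\begin{equation}\label{rho}
\rho(X)=\eta+\int_{\RR^3}e^{-|X-Y|}\ud\fn(Y).
\end{equation}
Then $\rho(X')\le e^{|X-X'|}\rho(X)$ and $\int_\T\rho=\eta|\T|+8\pi\fn(\T)$.

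Where $\rho$ is small the partition is nearly layered. A \emph{flat model} consists of an affine function $t$ with $|\nabla t|=1$, numbers $\bar x_i>0$ and $t_i$ with $t_{i+1}-t_i=\bar x_i+\bar x_{i+1}$, and a partition $\bar\chi$. In $\bar\chi$ the layer $\{t_i<t<t_{i+1}\}$ is filled by species $3$ if $i$ is even, and by one of the species $1,2$ if $i$ is odd. Its field is $\bar E=\bar x(t)\nabla t$, where $\bar x$ is piecewise affine with $\bar x(t_i)=(-1)^i\bar x_i$. At a given point, let $i$ be the index of the nearest plane $\{t=t_i\}$ and let $d=|t-t_i|$. Let $\mathcal N$ be the set where the species of $\chi$ is neither of the two species adjacent to that plane.

\begin{lemma}\label{flat}
For every $\varepsilon>0$ there is $\rho_0>0$ with the following property. If $\delta\le\rho_0$ and $\rho(X)\le\rho_0$, then $|E|<4/3$ in $B=B_{20}(X)$, and there is a flat model with $|\bar x_i-1|\le\varepsilon$ and
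\begin{align*}
&\int_B\big(|E-\bar E|^2+d\,|\chi-\bar\chi|\big)+|\mathcal N\cap B|\\
&\qquad+\int_{\Sigma\cap B}\Big(|\nu-(-1)^i\nabla t|^2+(|E|-\bar x_i)^2+\one_{d>1/4}\Big)\ud\HH\le C\rho(X).
\end{align*}
The constant $C$ is absolute.
\end{lemma}

The proof is given in the Appendix.

\subsection{Equilibria of Layered Configurations}

A \emph{word} is a sequence $s\in\{1,2\}^\ZZ$. It describes a stack in which layers of species $s_j$ are separated by layers of species $3$. We cut the stack where $E$ vanishes in species $3$. A resulting \emph{cell} is described by $v=(y,y',x^-,x^+)$. It consists of a length $x^-$ of species $3$, a length $\ell=x^-+x^+$ of species $1$ or $2$, and a length $x^+$ of species $3$. The numbers $y,y'$ are the values of $F$ at its ends. Its energy minus its length is
\[
\mathsf c(v)=V(x^-)+V(x^+)+\delta\big(x^-y^2+x^+y'^2+\ell Q\big),\qquad Q=\tfrac13(y^2+yy'+y'^2).
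\]
A \emph{chain} is a sequence of cells $v_j=(y_{j-1},y_j,x_j^-,x_j^+)$. Gauss' law for $F$ says that
\[
b_j:=y_j-y_{j-1}-w_{s_j}\ell_j
\]
vanishes. To treat all words at once we replace this constraint by the penalty $2\delta M|b_j|$, where $M=L^4$. We consider only cells in the box $|x^\pm-1|\le1/4$, $|y|,|y'|\le M^2$. There the Hessian of $\mathsf c$ satisfies
\begin{equation}\label{convex}
\nabla^2\mathsf c\,[\dot v,\dot v]\gtrsim|\dot x|^2+\delta(\dot y^2+\dot y'^2).
\end{equation}
An \emph{equilibrium} of $s$ is a chain in the box, together with multipliers $\zeta_j$, such that
\begin{align}
&\partial_{x^\pm}\mathsf c(v_j)=2\delta w_{s_j}\zeta_j,\label{E1}\\
&p_j:=2\delta\zeta_j+\partial_{y'}\mathsf c(v_j)=2\delta\zeta_{j+1}-\partial_y\mathsf c(v_{j+1}),\label{E2}\\
&|\zeta_j|\le M,\qquad\zeta_jb_j=M|b_j|.\label{E3}
\end{align}
Written out, \eqref{E2} is $2\delta$ times the equation
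\begin{equation}\label{E2b}
\zeta_{j+1}-\zeta_j=(x_j^++x_{j+1}^-)y_j+\tfrac16\ell_j(y_{j-1}+2y_j)+\tfrac16\ell_{j+1}(2y_j+y_{j+1}).
\end{equation}

\begin{lemma}\label{equil}
Every word has a unique equilibrium, and it satisfies $|x_j^\pm-1|\la\delta$ and $|y_j|\lesssim M^{3/4}$.

Suppose another chain in the box, with multipliers, satisfies \eqref{E1} up to an error $\varepsilon_j$, \eqref{E2} up to an error $\sqrt\delta\varepsilon_j$, and \eqref{E3} after $b_j$ is changed by at most $\varepsilon_j$, where $(\varepsilon_j)$ is bounded. Let dots denote its differences from the equilibrium. Then for every $j_0$, with $\varpi_j=e^{-c\sqrt\delta|j-j_0|}$,
\begin{equation}\label{stab}
\sum_j\varpi_j\big(|\dot x_j|^2+\delta\dot y_j^2+\delta^2\dot\zeta_j^2\big)\lesssim\sum_j\varpi_j\varepsilon_j^2 .
\end{equation}
In particular, if two words agree for $|j-j_0|\le n$, their equilibria differ at $j_0$ by at most $\delta^{-C}e^{-c\sqrt\delta n}$.
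\end{lemma}

\begin{proof}
For a periodic word, minimize $\sum(\mathsf c(v_j)+2\delta M|b_j|)$ over periodic chains in the box. There are multipliers satisfying \eqref{E3} for which \eqref{E1} and \eqref{E2} hold as variational inequalities. Since $\partial_{x^\pm}\mathsf c-2\delta w_{s_j}\zeta_j=V'(x^\pm)+\tO(\delta)$, we get $|x^\pm_j-1|\la\delta$. Where $|y_j|$ is largest, the right side of \eqref{E2b} has the sign of $y_j$ and modulus at least $|y_j|$. Hence the box constraints are inactive and $|y_j|\le2M$. Approximating a general word by periodic ones gives an equilibrium with the same bounds.

Now $|p_j|\lesssim\delta M$, and by \eqref{E2} and \eqref{E3},
\[
p_jy_j-p_{j-1}y_{j-1}=(y\partial_y+y'\partial_{y'})\mathsf c(v_j)+2\delta\zeta_j(w_{s_j}\ell_j+b_j)\ge\delta y_j^2-C\delta M .
\]
Multiply by $e^{-|j-j_0|/\sqrt M}$, sum by parts and use Young's inequality. This gives $y_{j_0}^2\lesssim M^{3/2}$.

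To prove \eqref{stab}, note first that \eqref{E1} gives
\[
\delta|\dot\zeta_j|\lesssim|\dot x_j|+\tO(\delta)(|\dot y_{j-1}|+|\dot y_j|)+\varepsilon_j.
\]
Multiply the differences of \eqref{E1} by $\varpi_j\dot x_j^\pm$ and those of \eqref{E2} by $\varpi_j\dot y_j$, and sum. With $\dot g_j$ the difference of the gradients $\nabla\mathsf c(v_j)$, we find
\begin{align*}
\sum_j\varpi_j\big(\dot g_j\cdot\dot v_j+2\delta\dot\zeta_j\dot b_j\big)\lesssim{}&\sum_j\varpi_j\varepsilon_j\big(|\dot x_j|+\sqrt\delta|\dot y_j|\big)\\
&+\sum_j|\varpi_{j+1}-\varpi_j|\,|\dot y_j|\big(\delta|\dot\zeta_{j+1}|+\tO(\delta)|\dot v_{j+1}|\big).
\end{align*}
The relation \eqref{E3} is monotone, so $\dot\zeta_j\dot b_j\ge-|\dot\zeta_j|\varepsilon_j$. By \eqref{convex}, the last sum can be absorbed if the constant $c$ in $\varpi_j$ is small. This proves \eqref{stab}, and hence uniqueness. For two different words take $\varepsilon_j=0$ where they agree and $\varepsilon_j=C$ elsewhere.
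\end{proof}

The reversal $v^*=(-y',-y,x^+,x^-)$ preserves $\mathsf c$ and $b$. By uniqueness, it carries the equilibrium of a word to that of the reversed word. Equilibria do not depend on $\sigma$, and by \eqref{stab} they depend continuously on $\theta$.

\subsection{Calibration of the Sturmian Words}

Given $t\in\RR$, let $a_j$ be the representative of $t-j\alpha$ modulo $1$, taken either always in $(-\frac12,\frac12]$ or always in $[-\frac12,\frac12)$. Set $s_j=1$ if $a_j-a_{j-1}=1-\alpha$, and $s_j=2$ if $a_j-a_{j-1}=-\alpha$. We call these words \emph{$\alpha$-words}. They form a compact set, and in each of them the letter $1$ has frequency $\alpha$. They are the Sturmian words of slope $\alpha$ if $\alpha$ is irrational, and the two alternating words if $\alpha=1/2$.

For an odd function $G$ put
\begin{equation}\label{moment}
\fm(v)=\Big(x^-+\frac\ell2\Big)G(y)+\Big(x^++\frac\ell2\Big)G(y')
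-\delta(y'^2-y^2)\Big(\frac{(x^-)^2+x^-x^++(x^+)^2}3+\frac{\ell^2}{12}\Big).
\end{equation}
This will be the coefficient with which a cell couples to mean curvature. Note that $\fm(v^*)=-\fm(v)$.

\begin{proposition}\label{calib}
Let $\alpha\in(0,1)$ be badly approximable or equal to $1/2$. There are $\theta$ with $|\theta-\alpha|\le\delta L^2$ (and $\theta=1/2$ if $\alpha=1/2$), a number $\sigma=4/3+\tO(\delta)$, an odd function $G$ with $|G'|\lesssim\delta L^2$, and an even function $K$ with $|K|\la\delta^{3/4}$ and $|K'|\la\delta^{1/2}$, such that the following holds. For the equilibrium of any word $s$, the numbers
\[
S_j=\mathsf c(v_j)+2\delta M|b_j|-G(y_j)+G(y_{j-1}),\qquad\fr_j=\fm(v_j)-K(y_j)+K(y_{j-1})
\]
satisfy:
\begin{itemize}
\item[(a)] $S_j\ge\delta M|b_j|$, and $S_j=0$ for all $j$ if and only if $s$ is an $\alpha$-word;
\item[(b)] $\fr_j^2\la\delta^{1/4}S_j$;
\item[(c)] if $S_j\le\delta^{23/20}$ on an interval $I$ of at most $\delta^{-1/20}$ integers, then $|\sum_{j\in I}\fm(v_j)|\la\delta$.
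\end{itemize}
\end{proposition}

\begin{proof}
In Steps 1--7, $\alpha$ is badly approximable and $\theta=\alpha+\delta\bar\zeta\alpha(1-\alpha)/4$, where $\bar\zeta\in[-L^2,L^2]$ is to be chosen.

\smallskip\noindent\textbf{Step 1.} \emph{The equilibrium of an $\alpha$-word satisfies}
\begin{equation}\label{shadow}
b_j=0,\qquad y_j=a_j+O(\sqrt\delta L),\qquad p_j=2\delta\bar\zeta+O(\delta L).
\end{equation}
Let $n=\lceil1/\delta\rceil$ and $A_j=\sum_{i=0}^{n-1}(1-i/n)a_{j-1-i}$. By \eqref{koksma}, $|A_j|\lesssim L$ and $A_{j+1}-A_j=a_j+O(\delta L)$. Consider the trial chain
\[
\tilde x_j^\pm=1+\tfrac12\delta w_{s_j}\bar\zeta,\qquad
\tilde y_j=\big(1+\tfrac14\delta\bar\zeta(1-2\alpha)\big)a_j,\qquad
\tilde\zeta_j=\bar\zeta+4A_j+\tfrac13(a_j-a_{j-1}).
\]
Since $(a_j-a_{j-1})^2=\alpha(1-\alpha)+(1-2\alpha)(a_j-a_{j-1})$, it has $\tilde b_j=\tO(\delta^2)$. It satisfies \eqref{E1} up to $O(\delta L)$ and \eqref{E2} up to $\tO(\delta^2)$. Thus \eqref{stab} applies with $\varepsilon_j=C\delta L$.

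Over any $\lceil\delta^{-1/2}\rceil$ consecutive indices, the root mean squares of $\dot x,\dot y,\dot\zeta$ are therefore $O(\delta L)$, $O(\sqrt\delta L)$ and $O(L)$. Summing the differences of \eqref{E2b} shows that $\dot\zeta$ oscillates by $O(L)$ on such a block. So $\zeta_j=\bar\zeta+O(L)$, which gives $|\zeta_j|<M$ and $b_j=0$. Then $|\dot y_j-\dot y_{j-1}|\lesssim|\dot x_j|+\tO(\delta^2)$, and the same argument gives $|\dot y_j|\lesssim\sqrt\delta L$.

\smallskip\noindent\textbf{Step 2.} \emph{An invariant Cantor set.}
Let $s\in\{1,2\}$ be a letter, $|y|\le2$ and $|p|\le\delta M$. The equations
\[
y'=y+w_s\ell,\qquad\partial_{x^\pm}\mathsf c=2\delta w_s\zeta,\qquad p=2\delta\zeta-\partial_y\mathsf c,\qquad p'=2\delta\zeta+\partial_{y'}\mathsf c
\]
determine a cell and a smooth map $\cT_s(y,p)=(y',p')$. Indeed, they reduce to $V'(x^\pm)=w_sp+O(\delta)$, with a smooth error term. By Step 1, $(y_j,p_j)=\cT_{s_j}(y_{j-1},p_{j-1})$ for $\alpha$-words. We have $\cT_s(-y',p')=(-y,p)$ and
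\begin{equation}\label{map}
y'=y+2w_s+\tO(\delta),\qquad p'=p+4\delta(y+y')+\tO(\delta^2),\qquad \mathrm d\mathsf c=p'\,\mathrm dy'-p\,\mathrm dy.
\end{equation}
In the variables $(y,p/\sqrt\delta)$,
\begin{equation}\label{diff}
\nabla\cT_s=I+\sqrt\delta\begin{pmatrix}0&w_s^2/2\\8&0\end{pmatrix}+\tO(\delta).
\end{equation}
A bounded slope $\lambda$ is thus sent to $\lambda+\sqrt\delta(8-w_s^2\lambda^2/2)+\tO(\delta)$. For a large constant $\lambda_+$, the cone of slopes in $[1,\lambda_+]$ is invariant, and in it the $y$-component is expanded by a factor at least $1+c\sqrt\delta$. The same holds for chords, by averaging \eqref{diff}.

Let $(y_j^\pm,p_j^\pm)$ belong to the two $\alpha$-words with $a_0=\pm1/2$. These words differ only at $j=0,1$ and are reversals of each other. So $y_j^-=-y_{-j}^+$ and $p_j^-=p_{-j}^+$. Put $h=y_0^+$ and
\[
d_j=y_j^--y_j^+=d_{-j},\qquad e_j=(p_j^--p_j^+)/\sqrt\delta=-e_{-j}.
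\]
From $e_0=0$, \eqref{shadow} and \eqref{map} we get $e_{-1}=(4+o(1))\sqrt\delta$.

For $j\le-1$ the vectors $(d_j,e_j)$ evolve by matrices of the form \eqref{diff}, and they tend to zero as $j\to-\infty$ by Lemma \ref{equil}. The product $d_je_j$ is strictly increasing by \eqref{diff}, hence positive. The slope $e_j/d_j$ lies in $[1,\lambda_+]$: otherwise it, or its reciprocal, would decrease by $c\sqrt\delta$ at each backward step and become negative. Consequently
\begin{equation}\label{gaps}
d_n>0,\quad|e_n|\lesssim d_n\quad(n\ne0),\qquad c\sqrt\delta\le d_{-1}\le C\sqrt\delta,\qquad1-2h=d_{-1}+\tO(\delta).
\end{equation}

Now regard $(y_0,p_0)$ as a function of $t\in(-\frac12,\frac12)$. If we replace all letters with $|j|>n$ by $1$, we get a step function with at most $2n+2$ jumps. By Lemma \ref{equil} these step functions converge exponentially fast, hence in total variation. So the increments of $(y_0,p_0)$ are the sums of its jumps. The jumps occur at $t\equiv\frac12-n\alpha$, $n\neq0$, and equal $(d_n,\sqrt\delta e_n)$.

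It follows that $y_0$ increases strictly from $-h$ to $h$. The \emph{gaps} $I_n=(y_n^+,y_n^-)=-I_{-n}$, $n\ne0$, are disjoint and have full measure in $[-h,h]$. Their complement $\mathcal A$ is the set of values $y_0$ of the $\alpha$-words. On $\mathcal A$ we have $p_0=P(y_0)$ for an even function $P$. The next letter $s_1$ equals $s$ exactly when $y_0\in J_s$, where
\[
J_1=[-h,y_{-1}^+],\qquad J_2=[y_{-1}^-,h].
\]

\smallskip\noindent\textbf{Step 3.} \emph{Closing the gaps.}
Push the segment joining $(y_{-k}^+,p_{-k}^+)$ to $(y_{-k}^-,p_{-k}^-)$ forward up to time $-1$, and let $k\to\infty$ along a subsequence. The curves are monotone, so they stay in the rectangles spanned by their endpoints. In the limit we obtain graphs over the gaps $I_n$, $n\le-1$, with slopes in $[\sqrt\delta,\lambda_+\sqrt\delta]$, each mapped onto the next. We use them to define $P$ on these gaps, and extend $P$ evenly.

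Then $P$ is $C\sqrt\delta$-Lipschitz on $[-h,h]$ and $P=2\delta\bar\zeta+O(\delta L)$. For $y\in J_s$,
\[
\cT_s(y,P(y))=(Ty,P(Ty)),
\]
where $T$ is increasing and Lipschitz on each $J_s$, with $T(J_1)=[y_1^-,h]$ and $T(J_2)=[-h,y_1^+]$. It maps $I_n$ onto $I_{n+1}$ for $n\ne-1$, and contracts by a factor $1-c\sqrt\delta$ when $n\ge1$. Denote the corresponding cell by $v(y)$. The involution $y\mapsto-Ty$ preserves each $J_s$, exchanges $I_n$ with $I_{-n-1}$, and satisfies $v(-Ty)=v(y)^*$.

Extend $P$ by a constant to $[h,1-h]$ and then $1$-periodically. It remains even and $C\sqrt\delta$-Lipschitz. Put $G(y)=\int_0^yP$.

\smallskip\noindent\textbf{Step 4.} \emph{Choice of $\theta$ and $\sigma$.}
By \eqref{map}, $\mathsf c(v(y))-G(Ty)+G(y)$ equals a constant $C_s$ on $J_s$. Evaluating at $y_{-1}^\pm$ gives
\[
C_1-C_2=\mathsf c(v_0^+)-\mathsf c(v_0^-)-2G(h)-\int_{I_{-1}}P=-2\delta\bar\zeta+O(\delta L).
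\]
Here $G(h)=\sum_{n\le-1}\int_{I_n}P$, and $\int_{I_n}P=\sum_{j\le n}(\mathsf c(v_j^-)-\mathsf c(v_j^+))$ for $n\le-1$. These series converge uniformly in $\bar\zeta$. So $C_1-C_2$ is continuous in $\bar\zeta$ and vanishes for some $|\bar\zeta|\le L^2$. We fix this value. Since $\sigma$ enters $\mathsf c$ only through the additive constant $2\sigma$, we can choose $\sigma=4/3+\tO(\delta)$ so that $C_1=C_2=0$.

\smallskip\noindent\textbf{Step 5.} \emph{Proof of (a).}
For $|y|\le M$ define
\[
U_s(y)=\min_{x^\pm}\big\{\mathsf c(y,y+w_s\ell,x^-,x^+)-G(y+w_s\ell)\big\}+G(y).
\]
The function minimized is uniformly convex in $x$. Its minimizer $x_s(y)=(1,1)+\tO(\delta)$ is $C\sqrt\delta$-Lipschitz. Let $T_sy$ be the corresponding value of $y+w_s\ell$. For $y\in J_s$ the cell $v(y)$ is a critical point, so $T_s=T$ and $U_s=0$ on $J_s$. In general
\begin{equation}\label{Uprime}
U_s'(y)=P(y)-P(T_sy)+(\partial_y+\partial_{y'})\mathsf c .
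\end{equation}
The last term equals $8\delta(y+w_s)+\tO(\delta^2)$ and is $\tO(\delta)$-Lipschitz.

Let $d=\operatorname{dist}(y,J_s)$. The interval $J_1$ is flanked by $[h-1,-h]$ and $I_{-1}$, and $J_2$ is flanked by $I_{-1}$ and $[h,1-h]$. On $I_{-1}$ the function $P$ has slope at least $\sqrt\delta$, while $P\circ T_s$ is constant. On the other flanking interval $P$ is constant, while $T_sy\in I_1$, where $-P$ has slope at least $\sqrt\delta$. By \eqref{gaps}, the statements about $T_s$ can fail only within $\tO(\delta)$ of the far endpoint. There $d\gtrsim\sqrt\delta$, and the resulting error is $\tO(\delta^{3/2})$. Thus on the flanking intervals $U_s$ increases away from $J_s$, with $|U_s'|\gtrsim\sqrt\delta\,d$.

Next, $2w_1=2w_2+1$ and $P$ is periodic, so \eqref{Uprime} gives
\[
U_1'(y)=U_2'(y)+4\delta+\tO(\delta^{3/2}),\qquad U_2'(y+1)=U_1'(y)+4\delta+\tO(\delta^{3/2}).
\]
Since $U_2'\ge0$ on $[y_{-1}^-,1-h]$, we get $U_1'\ge3\delta$ there. Then $U_1'\ge0$ on $[-h,1-h]$, so $U_2'\ge3\delta$ on $[1-h,2-h]$, and so on. The argument to the left is the same. Hence $U_s\gtrsim\min\{\sqrt\delta d^2,\delta d\}$.

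In an equilibrium $|y_j|\lesssim M^{3/4}$. Replacing $y_j$ by $y_j-b_j$ therefore changes $\mathsf c(v_j)-G(y_j)$ by at most $\delta M|b_j|$. With $d=\operatorname{dist}(y_{j-1},J_{s_j})$ we conclude that
\begin{equation}\label{slack}
S_j\ge\delta M|b_j|+c\,|x_j-x_{s_j}(y_{j-1})|^2+c\min\{\sqrt\delta d^2,\delta d\}.
\end{equation}
For $\alpha$-words, $S_j=0$ by Step 4. Conversely, if all $S_j$ vanish, then $y_{j-1}\in J_{s_j}$ and $y_j=Ty_{j-1}$ for all $j$. Such an orbit avoids $I_{-1}$ and $I_1$, and hence every gap. So $y_0\in\mathcal A$. As $T$ is injective, $s$ is the corresponding $\alpha$-word.

\smallskip\noindent\textbf{Step 6.} \emph{Proof of (b).}
The function $\varphi(y)=\fm(v(y))$ is $\tO(\delta)$ and $\tO(\delta)$-Lipschitz on each $J_s$. Define $K$ on $[-h,h]$ to be even, with $K(0)=0$ and
\[
K'=-\sum_{i\ge0}(\varphi\circ T^i)'\qquad\text{on } I_n,\ n\ge1,
\]
and extend it by a constant. The contraction in Step 3 gives $|K'|\la\delta^{1/2}$.

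The Lipschitz function $K\circ T-K-\varphi$ on $J_s$ has derivative zero on the gaps with $n\ge1$, and it is odd under $y\mapsto-Ty$. So its derivative vanishes on all gaps in $J_s$. It is therefore constant, and being odd it is zero.

In particular $K$ changes by $\tO(\delta)$ at each step of an orbit in $\mathcal A$. By \eqref{koksma} and \eqref{shadow}, $\lceil\delta^{-1/4}\rceil$ steps of an orbit are $\tO(\delta^{1/4})$-dense in $[-h,h]$. Hence $|K|\la\delta^{3/4}$.

Thus $\fm(v)-K(y')+K(y)$ is $\tO(\delta^{3/4})$, is $\tO(\delta^{1/2})$-Lipschitz, and vanishes on the cells $v(y)$. It follows that
\[
\fr_j^2\la\delta^{5/4}|b_j|+\delta|x_j-x_{s_j}(y_{j-1})|^2+\min\{\delta d^2,\delta^{5/4}d\}.
\]
Together with \eqref{slack} this proves (b).

\smallskip\noindent\textbf{Step 7.} \emph{Proof of (c).}
For $j\in I$, \eqref{slack} gives $|b_j|\le\delta^{3/20}$ and $|y_{j-1}|\le\frac12+C\delta^{3/20}$. So for some $t$ we have $y_j\equiv t-j\alpha+O(\delta^{1/10})$ modulo $1$ on $I$. The points $t-j\alpha$, $j\in I$, are $c\delta^{1/20}$-separated modulo $1$. Hence $y_j=a_j+O(\delta^{1/10})$ for all but $O(1)$ indices. Since $G$ is odd, \eqref{koksma} gives $|\sum_IG(y_j)|\la\delta$. Finally,
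\begin{equation}\label{mapprox}
\fm(v_j)=2G(y_{j-1})+2G(y_j)-\tfrac43\delta(y_j^2-y_{j-1}^2)+\tO(\delta^2),
\end{equation}
and (c) follows.

\smallskip\noindent\textbf{Step 8.} \emph{The case $\alpha=\theta=1/2$.}
Take $G=K=0$. By \eqref{convex}, $\mathsf c$ has a unique minimizer $v^s$ on $\{y'=y+w_s\ell\}$. It is invariant under reversal, so $v^s=(-w_sx_*,w_sx_*,x_*,x_*)$ with $x_*=1+O(\delta)$. Since $w_2=-w_1$, both $x_*$ and the minimum are the same for the two letters. Choose $\sigma$ so that the minimum is zero.

Let $\tilde v_j$ be $v_j$ with $y_j$ replaced by $y_j-b_j$. As in Step 5, $S_j\ge\delta M|b_j|+c\delta|\tilde v_j-v^{s_j}|^2$. The cells $v^1,v^2$ fit together only in alternation, and the alternating chain is an equilibrium with $p_j=0$. This gives (a). Since $\fm(v^s)=0$, we have $|\fr_j|\la\delta(|b_j|+|\tilde v_j-v^{s_j}|)$, which gives (b). Part (c) follows from \eqref{mapprox}.
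\end{proof}

From now on $\theta$ and $\sigma$ are those of Proposition \ref{calib}.

\subsection{A Divergence Inequality away from the Defects}

We first turn the equilibrium of a word into functions on the line. Put $x_{2j-1}=x_j^-$ and $x_{2j}=x_j^+$, and choose points $z_i$ with $z_{i+1}-z_i=x_i+x_{i+1}$. The $j$-th cell is $[z_{2j-1}-x_j^-,\,z_{2j}+x_j^+]$. Its \emph{core} is $[z_{2j-1},z_{2j}]$, with midpoint $z_j^c$. Define step functions by
\[
(\su,\sw,\mu)=\begin{cases}(1,\ w_{s_j},\ 2\delta w_{s_j}\zeta_j-\delta Q_j)&\text{on }(z_{2j-1},z_{2j}),\\(-1,\ 0,\ -\delta y_j^2)&\text{on }(z_{2j},z_{2j+1}).\end{cases}
\]
Let $x(z)$ and $y(z)$ be piecewise affine, with $x(z_i)=(-1)^ix_i$ and $y=y_j$ on $[z_{2j},z_{2j+1}]$. By \eqref{E2b}, $y$ has a primitive $\zeta$ whose mean on the $j$-th core is $\zeta_j$ for every $j$. Equation \eqref{E1} becomes
\begin{equation}\label{mu}
V'(x_i)=\mu(z_i-)+\mu(z_i+).
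\end{equation}

Let $\fs$ and $\fr$ equal $S_j/3$ and $\fr_j/3$ on $\{|z-z_j^c|<3/2\}$, and zero elsewhere. The function
\[
\epsilon=\mu-2\delta\sw\zeta+\delta y^2
\]
vanishes outside the cores. On the $j$-th core it has mean zero and derivative $2\delta yb_j/\ell_j$. So by Proposition \ref{calib}(a),
\begin{equation}\label{eps}
|\epsilon|\lesssim M^{-1/4}S_j\quad\text{on the $j$-th core}.
\end{equation}

Put $\tau_i=V(x_i)-x_iV'(x_i)=\sigma-\frac43x_i^3$. We define $m$ and $g$ by
\begin{equation}\label{mg}
\frac{\mathrm dm}{\mathrm dz}=\sum_i\tau_i\,\mathrm{Dirac}_{z_i}+2\delta\zeta\frac{\mathrm dy}{\mathrm dz}-\fs,\qquad
\frac{\mathrm dg}{\mathrm dz}=m-2\delta\zeta y-\fr,
\end{equation}
with $m=G(y_j)$ and $g=K(y_j)-\delta\zeta^2$ at the right end of the $j$-th cell.

These conditions are consistent. Multiplying \eqref{E1} by $x_j^\pm$ and adding gives $\tau_{2j-1}+\tau_{2j}=\mathsf c(v_j)-2\delta w_{s_j}\ell_j\zeta_j$. So the increment of $m$ over the cell is $\mathsf c(v_j)+2\delta\zeta_jb_j-S_j=G(y_j)-G(y_{j-1})$. Subtracting the two equations \eqref{E1} gives $2\ell_j(x_j^+-x_j^-)=-\delta(y_j^2-y_{j-1}^2)$. Integration by parts against $z-z_j^c$ then yields
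\begin{align*}
\int_{\text{cell}}m={}&\Big(x_j^-+\frac{\ell_j}2\Big)G(y_{j-1})+\Big(x_j^++\frac{\ell_j}2\Big)G(y_j)\\
&-\frac{\ell_j}2(\tau_{2j}-\tau_{2j-1})-\frac{\delta\ell_j^2}{12}(y_j^2-y_{j-1}^2)=\fm(v_j),
\end{align*}
which is the condition needed for $g$. We have the bounds
\begin{equation}\label{sizes}
|y|+|\zeta|\la1,\qquad|\mu|+|\tau_i|+|m|+\fs\la\delta,\qquad|g|\la\delta^{3/4},\qquad\fr^2\la\delta^{1/4}\fs .
\end{equation}

Next we attach a word to each large ball without defects. Fix a small absolute constant $\varepsilon$ in Lemma \ref{flat}, and then a small constant $\rho_1$. Choose once and for all a maximal $1$-separated set of points $q$, a smooth partition of unity $\vartheta_q$ supported in $B_2(q)$ with bounded derivatives, and a flat model at every $q$ with $\rho(q)\le\rho_0$. Normalize its function $t_q$ to vanish on a plane of the model nearest to $q$.

Call $B=B_r(X_0)$ \emph{regular} if $r\ge100$ and $\int_{100B}\rho\le\rho_1$. Then $\rho\le C\rho_1\le\rho_0$ on $99B$. By Lemma \ref{flat}, models at neighboring points have the same species on their overlap, and their planes and numbers $\bar x_i$ agree up to $O(\sqrt\rho)$. Since a ball is simply connected, we can orient the models and number their planes consistently on $60B$. Let $i(q)$ be the number of the plane $\{t_q=0\}$, and set
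\[
\Phi^0=\sum_q\vartheta_q\,(2i(q)+t_q),\qquad e=\sum_q\vartheta_q\nabla t_q .
\]
Then $|\nabla\Phi^0-e|\lesssim\varepsilon+\sqrt{\rho_1}$ and $|\nabla e|\lesssim\sqrt\rho$. Because $|Y|^{-2}$ is square integrable at infinity in $\RR^3$, the potential estimate \cite[Lemma 7.16]{GT} gives
\[
\operatorname*{osc}_{50B}e\lesssim\sup_X\int_{50B}\frac{|\nabla e(Y)|}{|X-Y|^2}\ud Y\lesssim\|\nabla e\|_{L^\infty(50B)}+\|\nabla e\|_{L^2(50B)}\lesssim\sqrt{\rho_1}.
\]
So on $50B$ the gradient $\nabla\Phi^0$ is within $1/100$ of a fixed unit vector, which we call the axis of $B$. Consider the cylinder about this axis with center $X_0$, radius $10r$ and half-height $25r$. In it, the level sets with $|\Phi^0-\Phi^0(X_0)|\le20r$ are connected graphs. Each of the corresponding layers therefore carries a single species. We read off these species and complete them arbitrarily to a word.

With the equilibrium of this word define
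\[
\Phi=\sum_q\vartheta_q\,(z_{i(q)}+t_q),\qquad n=\frac{\nabla\Phi}{|\nabla\Phi|}.
\]
The gradient $\nabla\Phi$ is also within $1/100$ of the axis. Fix an even cutoff $\vartheta$, equal to $1$ on $[-0.3,0.3]$ and supported in $[-0.35,0.35]$. Put
\begin{gather*}
H_i=\vartheta(\Phi^0-2i)\one_{\{u=-(-1)^i\}}+\big(1-\vartheta(\Phi^0-2i)\big)\one_{\{\Phi^0>2i\}},\\
\Sigma_i=\Sigma\cap\{|\Phi^0-2i|<0.3\}.
\end{gather*}
Thus $H_i$ indicates the upper side of the actual $i$-th interface $\Sigma_i$. If $f(z)$ is Lipschitz except for jumps $[f]_i$ at the points $z_i$, let
\[
f^H=f(\Phi)+\sum_i[f]_i\big(H_i-\one_{\{\Phi>z_i\}}\big).
\]
Then $\nabla f^H=f'(\Phi)\nabla\Phi+\sum_i[f]_i\nabla H_i$, where $f'$ is the pointwise derivative. Finally define
\[
\Psi=\sum_i(|E|-x_i)^2\,\HH\llcorner\Sigma_i,\qquad\varrho(X)=\rho(X)+\Psi(B_{30}(X)).
\]
The term $\beta$ in $\fn$ and the bound $|x_i-1|\la\delta$ give
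\begin{equation}\label{varrho}
\varrho\lesssim\rho+\delta^{9/5}.
\end{equation}

Let $X\in2B$. By Lemma \ref{flat}, the models near $X$ satisfy $|\bar x_i-x_i|^2\lesssim\varrho(X)$. Hence $\Phi$ differs from $z_{i(q)}+t_q$ by $O(\sqrt{\varrho(X)})$ in $C^2(B_1(X))$. Using Lemma \ref{flat} again, we get on $B_1(X)$:
\begin{gather}
\big||\nabla\Phi|-1\big|^2+|\nabla^2\Phi|^2\lesssim\varrho(X),\label{g1}\\
\int|E-x(\Phi)\nabla\Phi|^2+\sum_i\int|H_i-\one_{\{\Phi>z_i\}}|\,|\Phi-z_i|+\sum_i\int_{\Sigma_i}|\nu-(-1)^in|^2\lesssim\varrho(X),\label{g2}\\
\int\big(|u-\su^H|+|w-\sw^H|\big)+\sum_i\big\|\nabla H_i-(-1)^i\nu\HH\llcorner\Sigma_i\big\|+\HH\Big(\Sigma\setminus\bigcup_i\Sigma_i\Big)\lesssim\rho(X).\label{g3}
\end{gather}
Here $\|\cdot\|$ denotes total variation. Note that \eqref{g2} implies $\int|H_i-\one_{\{\Phi>z_i\}}|\lesssim\sqrt{\varrho(X)}$.

We associate with $B$ the vector field and the nonnegative measure
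\begin{align}
Z&=2\delta\zeta(\Phi)F-(\mu\su)^HE+(m-2\delta\zeta y)^Hn-g(\Phi)\big(n\Div n-(n\cdot\nabla)n\big),\label{Z}\\
\cG&=\Psi+\Big(\delta|F-y(\Phi)\nabla\Phi|^2+\tfrac12\fs(\Phi)\Big)\ud X .\notag
\end{align}

\begin{lemma}\label{diverg}
On a regular ball $B$,
\[
\tilde V(|E|)\,\HH\llcorner\Sigma+\delta|F|^2\ud X\ \ge\ \Div Z+\cG-\mathcal R,
\]
where $\mathcal R\ge0$ is a measure with $\mathcal R(B)\la\delta^{1/4}\int_{2B}\varrho$.
\end{lemma}

\begin{proof}
Call a measure negligible if its total variation on each $B_1(X)$ is $\tO(\delta^{1/4})\varrho(X)$. We omit the argument $\Phi$ in the profile functions. By \eqref{mu}, \eqref{mg}, \eqref{sizes}, \eqref{g1} and \eqref{g3}, the divergences of the four terms of $Z$ are, up to negligible measures,
\begin{align*}
&2\delta\sw^H\zeta+2\delta y\nabla\Phi\cdot F,\\
&-\mu^H+\sum_iV'(x_i)\,E\cdot\nu\ \HH\llcorner\Sigma_i,\\
&-(2\delta y^2+\fs)|\nabla\Phi|+(m-2\delta\zeta y)^H\Div n+\sum_i\tau_i(-1)^in\cdot\nu\ \HH\llcorner\Sigma_i,\\
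&-(m-2\delta\zeta y-\fr)|\nabla\Phi|\Div n .
\end{align*}
In the last line we used $n\cdot(n\cdot\nabla)n=0$ and
\[
\Div\big(n\Div n-(n\cdot\nabla)n\big)=(\Div n)^2-\operatorname{tr}\big((\nabla n)^2\big)=O(\varrho).
\]
We subtract these four expressions from the left side of the claimed inequality.

On $\Sigma_i$, by \eqref{tangent}, the resulting density is at least
\[
(|E|-x_i)^2+V'(x_i)\big(|E|-E\cdot\nu\big)+\tau_i\big(1-(-1)^in\cdot\nu\big).
\]
The last two terms are negligible by the definition of $\fn$ and \eqref{g2}. On the rest of $\Sigma$ we use $\tilde V\ge\sigma-4/3$ and \eqref{g3}.

The volume density is
\begin{align*}
&\delta|F-y\nabla\Phi|^2+\fs|\nabla\Phi|-\delta y^2(|\nabla\Phi|-1)^2+\big(\mu^H-2\delta\sw^H\zeta+\delta y^2\big)\\
&\qquad-\Big((m-2\delta\zeta y)^H-(m-2\delta\zeta y)|\nabla\Phi|\Big)\Div n-\fr|\nabla\Phi|\Div n .
\end{align*}
The third and fifth terms are negligible by \eqref{sizes}, \eqref{g1} and \eqref{g2}. The fourth equals
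\[
\epsilon^H-2\delta\sum_i[\sw]_i\big(H_i-\one_{\{\Phi>z_i\}}\big)\big(\zeta(\Phi)-\zeta(z_i)\big).
\]
The sum is negligible by \eqref{g2}. Since $H_i=\one_{\{\Phi>z_i\}}$ for $|\Phi-z_i|>0.4$, \eqref{eps} gives $|\epsilon^H|\lesssim M^{-1/4}\fs$. By \eqref{sizes}, the sixth term is at least $-\fs/4-\tO(\delta^{1/4})\varrho$. As $|\nabla\Phi|\ge0.99$, at least $\fs/2$ remains.
\end{proof}

The next two lemmas control the cost of gluing the fields $Z$, below and above the scale $r_*=\delta^{-1/2}L^2$.

\begin{lemma}\label{small}
Let $B$ be a regular ball of radius $r\le2r_*$. Let $0\le\Theta\le1$ be supported in $B$, with $\sqrt\Theta$ being $C/r$-Lipschitz. Let $W$ be a smooth vector field with $|W|\lesssim\sqrt\Theta/r$ and $|\nabla W|\lesssim r^{-2}$. Then $\int_{2B}\varrho\lesssim1$ and
\[
\Big|\int W\cdot Z\Big|\la\delta^{1/20}\Big(1+\int\Theta\ud\cG\Big).
\]
\end{lemma}

\begin{proof}
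The first claim follows from \eqref{varrho}. Write $\cG_\Theta=\int\Theta\ud\cG$. By \eqref{sizes}, \eqref{g1} and \eqref{g2},
\[
Z=(m-\mu\su x)(\Phi)\nabla\Phi+2\delta\zeta(\Phi)\big(F-y(\Phi)\nabla\Phi\big)+Z',\qquad\int_{B_1(X)}|Z'|\la\delta^{3/4}\sqrt{\varrho(X)}.
\]
By the Cauchy-Schwarz inequality, the last two terms contribute $\tO((\delta r\cG_\Theta)^{1/2}+\delta^{3/4}r^{1/2})$.

Let $\Lambda=\delta^{-1/20}$, and let $\bar m(z)$ be the mean of $m$ on $[z,z+\Lambda]$. Then $m-\bar m$ has a primitive of size $\tO(\delta\Lambda)$. The function $\mu\su x$ has the primitive $\mu x^2/2-\mu/2-\mu^2/4=\tO(\delta)$, which is continuous by \eqref{mu}. After an integration by parts, $(m-\bar m-\mu\su x)(\Phi)\nabla\Phi$ therefore contributes $\tO(\delta\Lambda r)$.

It remains to treat $\bar m$. If all cells contained in $[z,z+\Lambda]$ have $S_j\le\delta^{23/20}$, then $|\bar m(z)|\la\delta^{21/20}$ by Proposition \ref{calib}(c). Otherwise we use $|\bar m|\la\delta$. In both cases
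\[
\bar m(z)^2\la\delta^{21/10}+\delta^{17/20}\int_z^{z+\Lambda}\fs .
\]
Where $\Theta\ge C\Lambda^2/r^2$, the function $\Theta$ changes by a bounded factor along a segment of length $2\Lambda$ parallel to the axis. Elsewhere we again use $|\bar m|\la\delta$. Hence
\[
\int\Theta\,\bar m(\Phi)^2\la\delta^{21/10}r^3+\delta^2\Lambda^2r+\delta^{17/20}\Lambda\,\cG_\Theta .
\]
So $\int|W||\bar m(\Phi)|\la\delta^{21/20}r^2+\delta\Lambda r+(\delta^{4/5}r\cG_\Theta)^{1/2}$. Since $r\la\delta^{-1/2}$, all contributions are as claimed.
\end{proof}

\begin{lemma}\label{large}
Let $B,B'$ be regular balls with radii $r/2\le r'\le2r$. On $3B\cap3B'$, the numbers $x_i$ which they assign to the same interface differ by at most $\delta^{-C}e^{-c\sqrt\delta r}$, and their fields satisfy
\[
|Z_B-Z_{B'}|\le\delta^{-C}e^{-c\sqrt\delta r}(1+|F|).
\]
\end{lemma}

\begin{proof}
Reversing the orientation reflects all profile functions. It changes the signs of $n,x,y,m,\fr$ and keeps those of $\zeta,\mu,\su,g$, because $G$ is odd and $K$ is even. So $Z$ does not depend on the orientation, and it does not depend on the origin of the numbering either.

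Near a point of $3B\cap3B'$ we may therefore assume that both balls use the same orientation and numbering. They then have the same $\Phi^0$ and $H_i$, and their words agree for at least $cr$ letters on either side. By Lemma \ref{equil}, the equilibria differ by at most $\delta^{-C}e^{-c\sqrt\delta r}$ in the nearby cells. The coefficients in \eqref{Z} are Lipschitz functions of finitely many of these variables, with constants at most $\delta^{-C}$.
\end{proof}

\subsection{Identification of the Ground States}

\begin{definition}
Given an $\alpha$-word $s$, fill the $j$-th core $(z_{2j-1},z_{2j})$ of its equilibrium with species $s_j$, and fill the rest of the line with species $3$. An \emph{$\alpha$-stack} is a partition of $\RR^3$ obtained from this one by taking the product with $\RR^2$ and applying a rigid motion.
\end{definition}

All layers of an $\alpha$-stack have thickness $2+\tO(\delta)$. By Lemma \ref{equil}, the set of $\alpha$-stacks is compact in $L^1_{\rm loc}$.

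\begin{theorem}\label{main}
Let $\alpha\in(0,1)$ be badly approximable or equal to $1/2$. There is $\delta_0>0$ such that for every $0<\delta<\delta_0$ there are $\theta$ and $\sigma$ with the following properties. Here $|\theta-\alpha|\le\delta\log^2\delta$, and $\theta=1/2$ if $\alpha=1/2$.
\begin{itemize}
\item[(i)] $\cE(\chi)\ge|\T|$ for every flat torus $\T$ and every admissible $\chi$. On cubic tori, the infimum of $\cE/|\T|$ tends to $1$ as the side length tends to infinity.
\item[(ii)] Let $\chi^{(n)}$ be admissible on $\T_n$, with $\cE(\chi^{(n)})/|\T_n|\to1$. For all $R,\varepsilon>0$, the fraction of points $X\in\T_n$ for which $\chi^{(n)}$ is within $\varepsilon$ of some $\alpha$-stack in $L^1(B_R(X))$ tends to $1$.
\item[(iii)] If $\alpha$ is badly approximable, then $\cE(\chi)>|\T|$ for every $\T$ and every admissible $\chi$. Thus no periodic partition is a ground state. If $\alpha=1/2$, then $\cE(\chi)=|\T|$ exactly when $\chi$ is a $\frac12$-stack.
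\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Lower bound:} Define $R(X)$ by $\int_{B_{R(X)}(X)}\rho=\rho_1$. This function is positive and $1$-Lipschitz, and it is bounded because $\eta>0$. Replacing $\Gamma$ by a multiple, which does not change $\cE/|\T|$, we may assume that all these balls embed in $\T$.

By the Vitali lemma there are finitely many balls $B_k=B_{r_k}(X_k)$, $r_k=R(X_k)/100$, such that the $\frac1{10}B_k$ are disjoint and the $\frac12B_k$ cover $\T$. If $3B_k$ meets $3B_l$, then $r_k/2\le r_l\le2r_k$, so the balls $3B_k$ have bounded overlap. The balls $100B_k$ with $r\le r_k<2r$ also have bounded overlap, whence
\begin{equation}\label{count}
\#\{k:r\le r_k<2r\}\lesssim\int_\T\rho\qquad\text{for every }r>0 .
\end{equation}
Take standard bump functions $\psi_k$ on $B_k$ and set $\Theta_k=\psi_k^2/\sum_l\psi_l^2$. Then
\[
\nabla\Theta_k=\sum_lW_{kl},\qquad W_{kl}=\Theta_l\nabla\Theta_k-\Theta_k\nabla\Theta_l=-W_{lk},
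\]
with $|W_{kl}|\lesssim\sqrt{\Theta_k}/r_k$ and $|\nabla W_{kl}|\lesssim r_k^{-2}$. We split the last two terms of \eqref{lower} by this partition of unity.

On the balls with $r_k<100$ we have $\rho\gtrsim1$. By Lemma \ref{binary}, the area of $\Sigma$ in their union is $O(\int\rho)$. Since $\tilde V\ge\sigma-4/3$, they contribute at least $-\tO(\delta)\int\rho$.

The other balls are regular. Put $\cG_k^*=\int\Theta_k\ud\cG_k$. By Lemma \ref{diverg} they contribute at least
\begin{equation}\label{glue}
\sum_k\cG_k^*-\sum_k\mathcal R_k(B_k)-\sum_{k}\sum_l\int W_{kl}\cdot Z_k,
\end{equation}
where $k$ runs over regular balls.

If $r_k\le2r_*$, then $\mathcal R_k(B_k)\la\delta^{1/4}$ by Lemma \ref{small}. If $r_k>2r_*$, every $B_l$ meeting $3B_k$ is regular, and Lemma \ref{large} gives
\[
\int_{2B_k}\varrho_k\lesssim\int_{2B_k}\rho+\Psi_k(3B_k)\lesssim\int_{2B_k}\rho+\sum_l\int_{3B_k}\Theta_l\ud\Psi_l+\delta^{-C}r_k^3e^{-c\sqrt\delta r_k}.
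\]

In the double sum of \eqref{glue}, we combine the terms $(k,l)$ and $(l,k)$ whenever $r_k,r_l\ge r_*$. Lemma \ref{large} and the bound $|F|\le|F-y(\Phi)\nabla\Phi|+\tO(1)$ give
\[
\Big|\int W_{kl}\cdot(Z_k-Z_l)\Big|\le\delta^{-C}r_k^2e^{-c\sqrt\delta r_k}(1+\cG_k^*).
\]
Every other nonzero term has $r_k\le2r_*$, and is $\tO(\delta^{1/20})(1+\cG^*_k)$ by Lemma \ref{small}. Each $k$ has $O(1)$ neighbors $l$.

We now sum using \eqref{count}. There are $O(L)$ dyadic scales between $100$ and $2r_*$. The sum of $\delta^{-C}r^3e^{-c\sqrt\delta r}$ over dyadic $r\ge r_*$ is smaller than any power of $\delta$. So all errors together are $\tO(\delta^{1/20})(\int\rho+\sum_k\cG_k^*)$. Since $\int\rho=\eta|\T|+8\pi\fn(\T)$, for small $\delta$ we obtain from \eqref{lower}
\begin{equation}\label{final}
\cE(\chi)-|\T|+\eta|\T|\ \ge\ c\Big(\fn(\T)+\sum_k\cG_k^*\Big).
\end{equation}
The constants do not depend on $\eta$. Letting $\eta\to0$ gives $\cE(\chi)\ge|\T|$.

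\smallskip\noindent\textbf{Upper bound:} Take the cells $1,\dots,N$ of the equilibrium of an $\alpha$-word. They have $b_j=0$, and their energy minus their length is $G(y_N)-G(y_0)=O(1)$. Add one cell of each letter, with core lengths $\ell,\ell'\in[1,C]$ such that $w_1\ell+w_2\ell'=y_0-y_N$. This is possible because $w_1>0>w_2$.

The functions $x(z),y(z)$ now close up periodically, so $u$ and $w$ have mean zero and the partition is admissible. Its fields $E,F$ are obtained by subtracting the means of $x,y$, which lowers the energy. So its energy density is at most $1+O(1/N)$. A dilation by a factor $1+O(1/N)$ fits it to any large cube. This proves (i).

\smallskip\noindent\textbf{Minimizing sequences:} Apply \eqref{final} to $\chi^{(n)}$ with $\eta=1/n$. The measure $\rho\ud X+\sum_k\Theta_k\cG_k$ has mass $o(1)$ per unit volume. By Markov's inequality there are $R_n\to\infty$, and sets of points $X$ of relative measure tending to $1$, on which its mass in $B_{R_n}(X)$ tends to zero uniformly. It suffices to show that for any such points $X_n$, a subsequence of $\chi^{(n)}(X_n+\cdot)$ converges to an $\alpha$-stack.

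Choose $k$ with $\Theta_k(X_n)\ge c$. Then $r_k\to\infty$, so eventually $\Theta_k\ge c/2$ on any fixed ball about $X_n$. Hence $\rho$, $\Psi_k$ and $\fs(\Phi)$ tend to zero locally. Number the cells of $B_k$ starting from $X_n$, and pass to a subsequence along which the words converge. By Lemma \ref{equil} their equilibria converge, and the limit has $S_j=0$ for all $j$. By Proposition \ref{calib}(a) the limit is an $\alpha$-word. By \eqref{g1}, $\Phi$ converges along a subsequence to an affine function with unit gradient. By \eqref{g2} and \eqref{g3}, the partitions converge in $L^1_{\rm loc}$ to the corresponding stack. This proves (ii).

\smallskip\noindent\textbf{Equality:} If $\cE(\chi)=|\T|$, apply (ii) to the constant sequence. By compactness of $\T$ and of the set of stacks, $\chi$ is an $\alpha$-stack. The lattice $\Gamma$ contains a vector that is not parallel to the layers, so the word is periodic. This is impossible if $\alpha$ is irrational. If $\alpha=1/2$, a $\Gamma$-periodic stack is admissible and has $\mathsf c(v_j)=0$ for all $j$, so it attains equality.
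\end{proof}

\begin{remark}
Partitions of one- and two-dimensional tori extend trivially to three dimensions, and the upper bound uses one-dimensional partitions. So the same parameters have the same ground-state energy density in dimensions one and two, and for irrational $\alpha$ there is no periodic ground state there either.
\end{remark}

\begin{remark}
The threshold $\delta_0$ depends on a badly approximable $\alpha$ only through the constant $c$ in $\operatorname{dist}(n\alpha,\ZZ)\ge c/n$. For small $c$ there are uncountably many such $\alpha$, and by (ii) different slopes require different values of $\theta$. Hence for each small $\delta$ there are uncountably many $\theta$ for which \eqref{J}--\eqref{par} has no periodic ground state.
\end{remark}

\section{Concluding remarks}

We have identified the ground states of the three-dimensional sharp-interface ON energy for a family of parameters. Within this family the ground state can be the periodic phase $ABCB$ or a lamellar quasicrystal. Positive definiteness of $[\gamma_{ij}]$ and equality of the surface tensions therefore do not imply crystallization.

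The result has limits. The matrices \eqref{par} are close to rank one, and we do not treat the particular matrices derived for linear chains in \cite{NO,RW}. The composition $\theta$ is tuned to $\alpha$. By analogy with \cite{Au,BB} we expect the frequency of the letter $1$ to be a devil's staircase as a function of $\theta$, but we have not proved this. We also make no claim about the diffuse energy of \cite{JXZ} at fixed interface width.

\section{Appendix}

We prove Lemma \ref{flat}. Take $X=0$ and write $\rho=\rho(0)$, so that $\fn(B_R)\le e^R\rho$.

\smallskip\noindent\textbf{Step 1.} \emph{Closeness to a sawtooth.}
Consider a sequence of partitions with $\rho\to0$ and $\delta\to0$. By Lemma \ref{binary} and interior elliptic estimates, along a subsequence $u$ converges in $L^1_{\rm loc}$, $E$ converges locally uniformly, and $D$ converges weakly. In the limit $|E|\le4/3$, the function $u$ is locally constant on $\{|E|\ne1\}$, and $D=u\hat E\otimes\hat E$ on $\{0<|E|<4/3\}$.

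On $\{|E|\neq1\}$ the field $E$ is harmonic with divergence $\pm1$, so $\{E=0\}$ and $\{|E|=4/3\}$ are null sets. Hence $\nabla|E|=u\hat E$ a.e., and $\hat E$ is locally constant on $\{E\ne0\}$. Near a zero of $E$, the matrix $D$ is analytic and constant on an open set, hence constant. So $uD$ is constant on $\RR^3$.

After a rotation, $E=x_0(z)(0,0,1)$ with $|x_0'|=1$, where $z$ is the third coordinate. The slope changes sign only where $|x_0|=1$. Since $x_0$ is bounded, it is the sawtooth with extreme values $\pm1$.

Thus for small $\rho_0$ we may assume that $E$ is uniformly as close as we like, on a large fixed ball, to such a field. Shift $z$ so that the extrema lie at $z=2i$. We work in a large vertical cylinder, whose radius we decrease a bounded number of times, and with boundedly many indices $i$.

In the slab $\{1/8<z-2i<15/8\}$ we have $|E|\le0.9$, so $\beta\gtrsim1$. There $\Sigma\cup\Sigma_{12}$ has area $O(\rho)$. By the relative isoperimetric inequality, one species fills the slab up to volume $O(\rho)$. We call it the species of that layer. Species $3$ occurs in every second layer, because $\Div E=u$.

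\smallskip\noindent\textbf{Step 2.} \emph{The interfaces.}
In the slab $\{|z-2i|<7/8\}$ we have $0.1\le|E|<4/3$, and so $\|\nabla\hat E\|_{L^2}^2\lesssim\rho$. By Poincar\'e's inequality, $\|\hat E-\nu_i\|_{H^1}^2\lesssim\rho$ for a unit vector $\nu_i=\pm e_i$, with $e_i$ close to $(0,0,1)$. Apply the divergence theorem in $\{u=1\}$ to a cutoff times $|\hat E-\nu_i|^2\hat E$. This gives $\int_\Sigma|\hat E-\nu_i|^2\lesssim\rho$, and hence
\begin{equation}\label{tilt}
\int_{\Sigma\cap\{|z-2i|<0.8\}}|\nu-\nu_i|^2\ud\HH\lesssim\rho .
\end{equation}

Use coordinates $(Y',h)$ with $h$ along $e_i$ and origin on $\{z=2i\}$, in a cylinder $B'\times(-\frac34,\frac34)$. Call a line $\{Y'=\text{const}\}$ good if
\begin{itemize}
\item it does not meet $\Sigma_{12}$;
\item it does not cross $\Sigma$ at a point with $\nu\cdot\nu_i<0$;
\item on each of the segments $\frac14<\pm h<\frac12$ it contains the species of that layer on a set of positive length.
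\end{itemize}
By Step 1, \eqref{tilt} and slicing, the other lines form a set of area $O(\rho)$. Almost every good line crosses $\Sigma$ once and carries the correct species on both sides. On any line, the number of crossings with $\nu\cdot\nu_i>0$ exceeds the number with $\nu\cdot\nu_i<0$ by at most one. So, up to area $O(\rho)$, the surface $\Sigma$ consists of points over good lines with $|\nu-\nu_i|\le1/2$.

Let $f(Y')+3/4$ be the length of the part of the line on which $u$ has the sign of the lower layer. On good lines, $f$ is the height of the crossing. By \eqref{tilt}, $|\nabla f|$ is bounded by the sum of a function with squared $L^2$ norm $O(\rho)$ and a measure of mass $O(\rho)$. Let $\bar f$ be the mean of $f$. The potential estimate \cite[Lemma 7.16]{GT} gives $|f-\bar f|\le f_1+f_2$ with $\|f_1\|_{L^2}^2+\|f_2\|_{L^1}\lesssim\rho$. As $f$ is bounded, $\|f-\bar f\|_{L^2}^2\lesssim\rho$.

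Put $d_i=h-\bar f$. We have shown that a third species occupies volume $O(\rho)$ in the cylinder. We have also shown that the integral of $|d_i|$ is $O(\rho)$ over the set where $\chi$ differs from the partition with interface $\{d_i=0\}$.

Next, $\nabla|E|=D\hat E=u\nu_i+O(\sqrt\rho)$ in $L^2$. The horizontal components show that $|E|$ is within $O(\sqrt\rho)$ in $L^2$ of a function of $h$. On good lines, the vertical component shows that $|E|(Y',h)=|E|(Y',f(Y'))-|d_i|$ up to $O(\sqrt\rho)$ in $L^2$. Averaging in $h$, we find a constant $\bar x_i$, as close to $1$ as we like, such that in the cylinder
\begin{equation}\label{near}
\int_\Sigma(|E|-\bar x_i)^2\ud\HH+\int\big|E-(\bar x_i-|d_i|)\nu_i\big|^2\lesssim\rho .
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{The middle of a layer.}
Consider the layer between the interfaces $i$ and $i+1$. We may take $i=0$ and assume that $u=1$ is its sign; otherwise replace $(E,u)$ by $(-E,-u)$. By \eqref{near}, $E$ is within $O(\sqrt\rho)$ in $L^2$ of the affine fields
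\[
A_0=(d_0-\bar x_0)e_0\ \text{ on }\{0.3<z<0.6\},\qquad A_1=(d_1+\bar x_1)e_1\ \text{ on }\{1.4<z<1.7\}.
\]
Let $\kappa$ be the supremum of $|A_1-A_0|$ on the cylinder, and put $\Xi=E-A_0$. Let $\mathsf e=|E||D-u\hat E\otimes\hat E|+\one_{\{u=-1\}}$, so that $\|\mathsf e\|_{L^2}^2\lesssim\rho$ on $\{0.3<z<1.7\}$. Since $DE=E+O(\mathsf e)$ and $A_0$ is parallel to $e_0$,
\[
\Div(|\Xi|^2E)=u|\Xi|^2+2\,\Xi\cdot\big(DE-(e_0\cdot E)e_0\big)\ge|\Xi|^2-C|\Xi|\mathsf e .
\]
Test this with $\psi^2$, where $\psi(Y)=\psi_1(z)\psi_2(Y'-E'(Y))$ and primes denote the first two components. Here $\psi_1=1$ on $[0.4,1.6]$, $\psi_1$ is supported in $[0.3,1.7]$, and $\psi_2$ is a horizontal cutoff. Because $(E\cdot\nabla)(Y-E)=O(\mathsf e)$, the derivative of $\psi_2$ contributes only $C\int\psi|\Xi|\mathsf e$. We obtain $\|\Xi\|_{L^2}\lesssim\sqrt\rho+\kappa$ on $\{0.4<z<1.6\}$.

On this set $\Xi$ is a gradient with divergence $u-1$, so it is within $O(\sqrt\rho)$ in $L^2$ of a harmonic field. Suppose that $\kappa/\sqrt\rho$ were unbounded along a sequence. After division by $\kappa$, these harmonic fields would converge along a subsequence. The limit would vanish on $\{0.4<z<0.6\}$ and equal a nonzero affine field on $\{1.4<z<1.6\}$, contradicting analyticity. Hence $\kappa\lesssim\sqrt\rho$ and $\|\Xi\|_{L^2}^2\lesssim\rho$. In particular
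\[
|e_1-e_0|+\sup|d_0-d_1-\bar x_0-\bar x_1|\lesssim\sqrt\rho .
\]

\smallskip\noindent\textbf{Step 4.} \emph{The model.}
Number the interfaces so that $\nu_i=(-1)^ie_i$. Take $t=d_0$, $t_0=0$ and $t_{i+1}-t_i=\bar x_i+\bar x_{i+1}$, and give each layer its species from Step 1. Outside the cylinder, continue with $\bar x_i=1$ and arbitrary letters. By Step 3, $d_i=t-t_i+O(\sqrt\rho)$ in $C^1$. The estimates of Steps 1--3 therefore remain valid with $t-t_i$ in place of $d_i$, and together they give Lemma \ref{flat}. \qed

\begin{thebibliography}{99}

\bibitem{ABLW} S. Alama, L. Bronsard, X. Lu, C. Wang, Periodic minimizers of a ternary non-local isoperimetric problem, arXiv:1912.08971.

\bibitem{ACO} G. Alberti, R. Choksi, F. Otto, Uniform energy distribution for an isoperimetric problem with long-range interactions, J. Amer. Math. Soc. 22 (2009).

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, Functions of Bounded Variation and Free Discontinuity Problems, Oxford University Press, 2000.

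\bibitem{Au} S. Aubry, Exact models with a complete devil's staircase, J. Phys. C 16 (1983).

\bibitem{BB} P. Bak, R. Bruinsma, One-dimensional Ising model and the complete devil's staircase, Phys. Rev. Lett. 49 (1982).

\bibitem{BL} X. Blanc, M. Lewin, The crystallization conjecture: a review, EMS Surv. Math. Sci. 2 (2015).

\bibitem{DR} S. Daneri, E. Runa, A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions, preprint, 2024.

\bibitem{EKM} A. van Enter, H. Koivusalo, J. Miekisz, Sturmian ground states in classical lattice-gas models, arXiv:1906.12103.

\bibitem{vGP} Y. van Gennip, M. A. Peletier, Copolymer-homopolymer blends: global energy minimisation and global energy bounds, Calc. Var. Partial Differential Equations 33 (2008).

\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

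\bibitem{GS} A. Giuliani, R. Seiringer, Periodic striped ground states in Ising models with competing interactions, Comm. Math. Phys. 347 (2016).

\bibitem{Hu} J. Hubbard, Generalized Wigner lattices in one dimension and some applications to tetracyanoquinodimethane (TCNQ) salts, Phys. Rev. B 17 (1978).

\bibitem{JK} W. Jin, R. V. Kohn, Singular perturbation and the energy of folds, J. Nonlinear Sci. 10 (2000).

\bibitem{JXZ} S. Joo, X. Xu, Y. Zhao, Analysis for Allen-Cahn-Ohta-Nakazawa model in a ternary system, arXiv:2005.09185.

\bibitem{KN} L. Kuipers, H. Niederreiter, Uniform Distribution of Sequences, Wiley, 1974.

\bibitem{MMP} R. S. MacKay, J. D. Meiss, I. C. Percival, Transport in Hamiltonian systems, Physica D 13 (1984).

\bibitem{NO} H. Nakazawa, T. Ohta, Microphase separation of ABC-type triblock copolymers, Macromolecules 26 (1993).

\bibitem{Re} D. Reggiani, Global minimality of lamellae for isotropic Ohta-Kawasaki and Yukawa energies, arXiv:2610.08485.

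\bibitem{RW} X. Ren, J. Wei, Triblock copolymer theory: ordered ABC lamellar phase, J. Nonlinear Sci. 13 (2003).

\bibitem{XD} Z. Xu, Q. Du, On the ternary Ohta-Kawasaki free energy and its one-dimensional global minimizers, arXiv:2111.09877.

\end{thebibliography}

\end{document}
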